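\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CIc}{{\mathcal C}^\infty_{\rm c}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bs}{{\boldsymbol\sigma}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Global quantum monodromy and exact semi-classical trace formul{\ae}}
\author{Claude}
\date{Autonomous unpublished manuscript}

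\begin{document}
\maketitle

\section{Introduction}

A semi-classical trace formula compares the eigenvalues of a quantum Hamiltonian with the closed orbits of the classical one. Sj\"ostrand and Zworski \cite{SZ} showed that the comparison passes through an operator in one dimension less, the quantum monodromy operator, which quantizes a Poincar\'e map. Their formula is microlocal near a single isolated orbit, it covers a bounded range of times with time zero left out, and it holds modulo $\OO(h^\infty)$.

Here we remove these restrictions. We construct one monodromy operator for a whole interval of regular energy surfaces, with no assumption on the flow, and obtain an exact identity valid for all times. For Anosov flows we deduce Gutzwiller's formula up to any multiple of $\log(1/h)$.

The model is Poisson's formula. For $P=hD_x$ on $\RR/2\pi{\mathbb Z}$ and $M(z)=e^{2\pi iz/h}$, it reads
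\[
\tr\phi(P)=\frac1h\int\phi\,dz+\frac1\pi\sum_{k\ge1}\int\phi\,\Im\big(M^{k-1}\partial_zM\big)\,dz\,.
\]
In general, let $X$ be a compact manifold of dimension $n\ge2$. Let $P$ be a self-adjoint classical $h$-pseudodifferential operator on $X$, of order $k_0\ge0$ and with principal symbol $p$, for instance $P=-h^2\Delta+V$. Let $\II$ be a bounded open interval such that, for $\lambda\in\overline\II$,
\begin{equation}\label{eq:hyp}
|p-\lambda|\ge\langle\xi\rangle^{k_0}/C\ \text{ for }|\xi|\ge C\,,\qquad p=\lambda\ \Longrightarrow\ dp\neq0\,.
\end{equation}
We write $\hat f(t)=\int e^{-its}f(s)\,ds$.

\begin{thm}\label{t:1}
There are constants $0<\tau\le T_0$ and, for small $h$, matrices $M(z)=M(z,h)$ of size $\OO(h^{1-n})$, holomorphic in $z$ near $\overline\II$, with the following properties.

\noindent{\rm(i)} For $z\in\II$ we have $\|M(z)\|\le1$. Modulo $\OO(h^\infty)$, $M(z)$ is an $h$-Fourier integral operator associated to Poincar\'e maps between finitely many transversals in $p^{-1}(z)$, with flight times in $[\tau,T_0]$. The zeros of $\det(I-M(z))$ in $\II$ are the eigenvalues of $P$, with multiplicities.

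\noindent{\rm(ii)} For every $\phi\in\CIc(\II)$,
\begin{equation}\label{eq:main}
\tr\phi(P)=\int\phi\,\rho\,dz+\frac1\pi\sum_{k\ge1}\int\phi\,\Im\tr\big(M^{k-1}\partial_zM\big)\,dz\,,
\end{equation}
and the series converges absolutely. Here $\rho\sim(2\pi h)^{-n}\sum_{j\ge0}h^j\rho_j(z)$ in ${\mathcal C}^\infty(\II)$, and $\rho_0(z)$ is the Liouville volume of $p^{-1}(z)$.

\noindent{\rm(iii)} Fix $\chi\in\CIc(\II)$ and let $\phi(z)=f(z/h)\chi(z)$ with $\supp\hat f\subset[-T,T]$. If $K\ge1+3T/\tau$ is an integer, the terms with $k>K$ contribute $\OO(h^\infty)\|\hat f\|_{L^1}$ to \eqref{eq:main}, uniformly in $T$ and $f$.
\end{thm}

Closed orbits may be degenerate, dense or absent, and $T$ may depend on $h$ in any way. The operator $M$ is described explicitly in Proposition \ref{p:M}. Since it is a contraction, changing it by $\OO(h^\infty)$ changes $\tr M^k$ by $\OO(h^\infty)$ as long as $k\le h^{-N}$. Its phase and symbol, which come from orbit segments of length at most $T_0$, therefore determine the trace modulo $\OO(h^\infty)$ up to any polynomial time.

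Theorem \ref{t:2} in Sect.\ref{pf} allows an arbitrary pseudodifferential operator in the trace, in place of the cut-off used in \cite{SZ}. It also gives an exactly unitary matrix $\cU(z)$ for which
\[
\tr\phi(P)=\frac1{2\pi i}\sum_{k\in{\mathbb Z}}\int\phi\,\tr\big(\cU^{k-1}\partial_z\cU\big)\,dz\,.
\]
Families $P(z)$ which are non-linear in $z$, as in \cite[Theorem 2]{SZ}, are treated in the Appendix.

When the flow on $p^{-1}(0)$ is Anosov, Theorem \ref{t:3} in Sect.\ref{an} shows that Gutzwiller's expansion, taken to order $N$, has an error $\OO(h^Ne^{\Lambda T})$ with $\Lambda$ {\em independent of $N$}. It is thus valid for $T\le C\log(1/h)$ with any $C$. For flows with variable hyperbolicity, the results we know of require $C$ to be small: see Jakobson--Polterovich--Toth \cite{JPT}, Schenck \cite{Sch} and Moy \cite{Moy}, who also allows certain rough perturbations not considered here. Faure \cite{Fa} reached every $C$ for quantized Anosov maps of the two-torus. Unlike Theorem \ref{t:1}, our expansion over individual orbits does not reach polynomial times.

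Quantization by a condition $\det(I-M(z))=0$ was proposed by Bogomolny \cite{Bo} and by Doron and Smilansky \cite{DS}; see also Prosen \cite{Pr}. The closest mathematical work is that of Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ} on resonances. They need transversals whose boundaries avoid the trapped set, which is impossible when the whole energy surface is trapped. The algebra leading from a unitary secular equation to an exact trace formula is well known \cite{KS,GS}, and $\cU$ is a form of Liv\v{s}ic's characteristic function \cite{Li}. The new point is that the matrix can always be made a quantized Poincar\'e map, with the Weyl density as the smooth term.

\section{Outline of the proof}

For $n\ge2$ there is no compact transversal without boundary, since it would be a closed manifold with an exact symplectic form. Transversals therefore have edges, and the first return map is discontinuous. We deal with this by letting the transversals fade out gradually. The mechanism can be seen on the circle.

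Let $P=hD_x$, $x_1=0$, $x_2=\pi$, and let $g$ be a real function supported near $0$ with $\int g=1$. Give the two points the weights $a_1=1$ and $a_2=a\in[0,1]$, and put $\alpha=\operatorname{diag}(a_1,a_2)$,
\[
R_-(z)v=\sum_ja_jv_j\,g(x-x_j)e^{iz(x-x_j)/h}\,,\qquad R_+(z)=R_-(\bar z)^*\,.
\]
As in \cite{SZ} we use a Grushin problem, but with a non-zero corner:
\begin{equation}\label{eq:gr}
\cP(z)=\begin{pmatrix}\frac ih(P-z)&-R_-\\ R_+&I-\frac12\alpha^2\end{pmatrix},\qquad
\cP(z)^{-1}=\begin{pmatrix}E&E_+\\ E_-&I-M\end{pmatrix}.
\end{equation}
Suppose that $\cP(u,u_-)=(0,v)$. Then $u=w_j^-e^{iz(x-x_j)/h}$ just before $x_j$, and $u=w_j^+e^{iz(x-x_j)/h}$ just after it. The first row gives $w^+=w^-+\alpha u_-$, and $R_+u=\alpha(w^-+w^+)/2$. The second row then gives
\[
Mv=\alpha w^-\,,\qquad w^+=(I-\alpha^2)w^-+\alpha v\,.
\]
So a point of weight $a$ records and emits with amplitude $a$, and transmits with amplitude $1-a^2$. With $\omega=e^{i\pi z/h}$ we find
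\[
M=\begin{pmatrix}(1-a^2)\omega^2&a\omega\\ a\omega&0\end{pmatrix},\qquad\det(I-M)=1-e^{2\pi iz/h}\,.
\]
As $a$ goes from $0$ to $1$ the second transversal appears, and the determinant does not change.

In general $\alpha$ is a pseudodifferential operator on a family of transversals, and every orbit soon meets the region where $\alpha=I$. Nothing is transmitted there. This makes $\cP$ invertible and expresses $M$ through orbits of bounded length (Sect.\ref{gr}). The symmetry of \eqref{eq:gr} gives $\|M\|\le1$ with no error term, and this is what allows all times. In Sect.\ref{an} we write $\tr M^k$ as a sum of Laplace integrals in dimension $2(n-1)k$, and hyperbolicity gives a Gaussian bound which is uniform in $k$.

\section{Semi-classical operators in a logarithmic strip}\label{sc}

We use the calculus of \cite{DiSj,Zw}, on half-densities. Symbols and amplitudes are classical, that is, they have expansions in powers of $h$. An $\OO(h^\infty)$ smoothing remainder is always allowed, with no regularity in $h$.

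Fix intervals $\II\Subset\II_1\Subset\II_2$ such that \eqref{eq:hyp} holds on $\overline\II_2$, and a real $\psi\in\CIc(\II_2)$ equal to $1$ near $\overline\II_1$. Then $\psi(P)$ is a compactly microlocalized pseudodifferential operator of rank $\OO(h^{-n})$. Let $T_*>0$ be a lower bound for the periods of closed orbits in $p^{-1}(\overline\II_2)$. Put
\begin{gather*}
d=n-1\,,\quad\Phi^t=\exp tH_p\,,\quad\Sigma_\lambda=p^{-1}(\lambda)\,,\quad\cA=\cA(z)=\tfrac ih(P-z)\,,\\
\Omega_L=\{z:\ \Re z\in\II_1\,,\ |\Im z|<Lh\log(1/h)\}\,.
\end{gather*}
All statements about $\Omega_L$ are for any fixed $L$ and for $h<h(L)$.

To prove an $\OO(h^\infty)$ estimate uniformly in $\Omega_L$, it is enough to prove it along each sequence $h\to0$, $z=z(h)\to\lambda\in\overline\II_1$. Wave front sets refer to such a sequence. A family is {\em tempered} if its norm is bounded by a power of $1/h$; the factors $e^{C|\Im z|/h}$ are tempered. We write $u\equiv v$ near a set if $\WF(u-v)$ misses it. We say that $u$ is {\em concentrated} on a compact set if $\|(I-B)u\|=\OO(h^\infty)$ for every compactly microlocalized $B$ equal to $I$ near that set.

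We need the following standard facts. By ellipticity, if $u$ is tempered and $\cA u$ is concentrated on $\Sigma_\lambda$, then so is $u$. By Egorov's theorem and the formula $u-e^{-t\cA}u=\int_0^te^{-s\cA}\cA u\,ds$, for $m\in\Sigma_\lambda$,
\begin{equation}\label{eq:duh}
\cA u\equiv0\ \text{ near }\Phi^{[-t,0]}m\quad\Longrightarrow\quad u\equiv e^{-t\cA}u\ \text{ near }m\,.
\end{equation}
Near each point of $p^{-1}(\II_2)$ there is a {\em normal form} \cite[Proposition 3.5]{SZ}. It consists of symplectic coordinates $\kappa(x_1,\xi_1,y)$, $y\in T^*\RR^d$, with $p\circ\kappa=\xi_1$, and a compactly microlocalized Fourier integral operator ${\mathsf T}:L^2(X)\to L^2(\RR^n)$ quantizing $\kappa^{-1}$, such that microlocally
\[
{\mathsf T}P=hD_{x_1}{\mathsf T}\,,\qquad{\mathsf T}^*{\mathsf T}=I\,,\qquad{\mathsf T}{\mathsf T}^*=I\,.
\]
Unitarity is obtained by replacing ${\mathsf T}$ with ${\mathsf T}({\mathsf T}^*{\mathsf T})^{-1/2}$, since ${\mathsf T}^*{\mathsf T}$ commutes microlocally with $P$.

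If $\theta\in\CIc((-T_*,T_*))$ equals $1$ near $0$ and $A$ is pseudodifferential of order $0$, then in ${\mathcal C}^\infty(\II_1)$
\begin{equation}\label{eq:weyl}
\frac1{2\pi h}\int\theta(t)\tr\big(Ae^{-t\cA(z)}\psi(P)\big)dt\sim(2\pi h)^{-n}\sum_{j\ge0}h^j\rho_{A,j}(z)\,,
\end{equation}
where $\rho_{A,0}(z)$ is the integral of $\sigma(A)$ over $\Sigma_z$ for the Liouville measure. Indeed, only small $t$ contribute. A partition of unity reduces the claim to $P=hD_{x_1}$, where $\tr(e^{-itD_{x_1}}b^w)=(2\pi h)^{-n}\int e^{-it\xi_1/h}b\,dx\,d\xi$, and Fourier inversion concludes.

Finally, for $y=(q,\xi)\in T^*\RR^d$ let $e_y(x)=(\pi h)^{-d/4}e^{i\xi\cdot(x-q)/h-|x-q|^2/2h}$. The anti-Wick quantization
\[
\Op^{\rm aw}(b)=(2\pi h)^{-d}\int b(y)\langle\,\cdot\,,e_y\rangle e_y\,dy
\]
is pseudodifferential, with $\Op^{\rm aw}(1)=I$ and $\|\Op^{\rm aw}(b)\|\le\sup|b|$.

\section{Partially transparent sections and quantum transport}\label{se}

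The construction of disjoint transversals is classical; compare \cite{BW}.

\begin{lem}\label{l:sec}
Fix $0<T_0<T_*/3$. There are $\tau\in(0,T_0]$, $\epsilon\in(0,\tau/100)$ and, for $1\le j\le J$, open sets $V_j\Subset\RR\times T^*\RR^d$, functions $a_j\in\CIc(V_j;[0,1])$ and normal forms $(\kappa_j,{\mathsf T}_j)$, valid near the pairwise disjoint boxes $\kappa_j([-10\epsilon,10\epsilon]\times\overline V_j)$, with the following property.

Call $\kappa_j(0,\lambda,y)$, for $(\lambda,y)\in V_j$, a {\em section point}. Call it {\em active} if $(\lambda,y)\in\supp a_j$, and {\em opaque} if $a_j=1$ near $(\lambda,y)$. Then successive section points on an orbit are at least time $\tau$ apart, and every open orbit segment of length $T_0$ in $p^{-1}(\overline\II_1)$ contains an opaque point.
\end{lem}

\begin{proof}
Choose finitely many compact pieces of hypersurfaces $\{x_1=0\}$ in normal form charts, whose interiors, moved by the flow for $|t|<T_0/4$, cover $p^{-1}(\overline\II_1)$. We make them disjoint one at a time. A short orbit segment through a point of the next piece meets the earlier pieces in a finite set. So a compact neighbourhood of that point in the piece can be slid along the flow, within its chart and by a time less than $T_0/4$, so as to miss them. Cover the piece by the interiors of finitely many such neighbourhoods, and slide them by distinct times.

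Now every point is within time less than $T_0/2$ of the interior of one of the resulting disjoint compact pieces. Let the $V_j$ parametrize slightly larger pieces with disjoint closures, and let $a_j=1$ on the original ones. Transversality and compactness give $\tau$, and we then take $\epsilon$ small.
\end{proof}

When $z\to\lambda$, we identify a point $y$ of the $j$-th copy of $T^*\RR^d$ with the section point $\kappa_j(0,\lambda,y)$, provided $(\lambda,y)\in V_j$. We fix real functions in $\CIc(\RR)$ as follows:
\begin{itemize}
\item $g$ is supported in $(-\epsilon,\epsilon)$ with $\int g=1$, and $g_\pm=g(\,\cdot\mp2\epsilon)$;
\item $b_0$ is supported in $(-10\epsilon,10\epsilon)$ and equals $1$ on $[-4\epsilon,4\epsilon]$;
\item $\theta$ is even, supported in $(-30\epsilon,30\epsilon)$, and equals $1$ on $[-20\epsilon,20\epsilon]$.
\end{itemize}

To quantize the weights holomorphically, put
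\[
\tilde a_j(z,y)=\frac1{2\pi h}\iint e^{it(z-\lambda)/h}\theta(t)a_j(\lambda,y)\,d\lambda\,dt\,.
\]
This is entire in $z$ and real for real $z$. Taylor's formula for $e^{-t\Im z/h}$ shows that, in $\Omega_L$ and with all $y$-derivatives,
\[
\tilde a_j(z,y)\sim\sum_l\partial_\lambda^la_j(\Re z,y)(i\Im z)^l/l!\,.
\]
Let $\Pi$ be the spectral projection of $|x|^2+|hD_x|^2$ on $L^2(\RR^d)$ for an interval $[0,R]$, with $R$ so large that $\Pi=I$ microlocally over all the $V_j$. Set
\[
\cH=(\operatorname{ran}\Pi)^J\,,\qquad\alpha(z)=\mu^{-1}\bigoplus_j\Pi\Op^{\rm aw}(\tilde a_j(z))\Pi\,,\qquad c=I-\alpha^2\,,
\]
where $\mu=\max(1,\sup_{j,\,z\in\RR,\,y}|\tilde a_j|)=1+\OO(h^\infty)$. Then $\dim\cH=\OO(h^{1-n})$. For real $z$ we have $\alpha=\alpha^*$ and $0\le c\le I$ exactly. In $\Omega_L$, $\alpha$ is pseudodifferential and $\|\alpha\|\le1+o(1)$. Its range is concentrated on the active points, and $c$ vanishes microlocally at the opaque points.

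For real $b\in\CIc((-10\epsilon,10\epsilon))$ define
\[
K_{j,b}(z)w={\mathsf T}_j^*\big(b(x_1)e^{izx_1/h}w(x')\big)\,,\qquad C_{j,b}(z)=K_{j,b}(\bar z)^*\,.
\]
These operators are entire in $z$. Microlocally they relate $y$ to the points $\kappa_j(x_1,\lambda,y)$ with $x_1\in\supp b$, and over $V_j$
\begin{equation}\label{eq:KC}
\cA K_{j,b}\equiv K_{j,b'}\,,\qquad C_{j,b_1}K_{j,b_2}\equiv\Big(\int b_1b_2\Big)I\,.
\end{equation}
We call $w_j^\pm=C_{j,g_\pm}u$ the outgoing and incoming data of $u$. Let $\ell\subset[-3\epsilon,3\epsilon]$ be a compact interval containing $\supp g_\pm$, for one choice of sign. If $\cA u\equiv0$ near the segment $\kappa_j(\ell\times\{(\lambda,y)\})$, then
\begin{equation}\label{eq:ode}
u\equiv K_{j,b_0}w_j^\pm\quad\text{near that segment.}
\end{equation}
To see this, apply to ${\mathsf T}_ju$ cut-offs in $\xi_1$ and $y$. They commute with $hD_{x_1}$, and we are left with the ordinary differential equation $(\partial_{x_1}-iz/h)r=\OO(h^\infty)$.

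The next lemma is the transport of microlocal solutions from \cite[Sect.4]{SZ} and \cite{NSZ}, in a form which is entire in $z$.

\begin{lem}\label{l:U}
Let $m=\kappa_j(0,\lambda,y)$ and $m'=\Phi^tm=\kappa_i(0,\lambda,y')$ be section points, with $\tau\le t\le T_0$. Let $F_z$ be the Poincar\'e map at energy $z$ along this segment, and put
\[
U(z)=C_{i,g_-}(z)\,e^{-(t-4\epsilon)\cA(z)}K_{j,b_0}(z)\,.
\]
\noindent{\rm(a)} For $\Im z\ge0$ we have $\|U(z)\|\le Ce^{-\tau\Im z/2h}$.

\noindent{\rm(b)} Suppose that $\cA u\equiv0$ near the part of the segment from $x_1=\epsilon$ in the $j$-th box to $x_1=-\epsilon$ in the $i$-th box. Then $w_i^-\equiv Uw_j^+$ near $y'$. The same holds, with the same $U$, for all nearby segments, including those at nearby energies.

\noindent{\rm(c)} For real $z$ near $\lambda$ and microlocally near $(y',y)$, $U(z)$ is a unitary Fourier integral operator associated to $F_z$, with phase and amplitude smooth in $z$.
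\end{lem}

\begin{proof}
The norm is at most $Ce^{-(t-17\epsilon)\Im z/h}$, which gives (a).

The map $\Phi^{-(t-4\epsilon)}$ takes $\{x_1\in\supp g_-\}$ in the $i$-th box into $\{\epsilon<x_1<3\epsilon\}$ in the $j$-th box, along the given segment and along nearby ones. So (b) follows from \eqref{eq:duh} and \eqref{eq:ode}.

For (c), the operator $W={\mathsf T}_ie^{-i(t-4\epsilon)P/h}{\mathsf T}_j^*$ is a microlocally unitary Fourier integral operator commuting with $hD_{x_1}$. Its canonical transformation preserves $\xi_1$. After a linear symplectic change of $y$, it therefore has a generating function $x_1\eta_1+\varphi(\eta_1,x',\eta')$, and $\varphi(z,\cdot)$ generates $F_z$. The commutation makes the amplitude independent of $x_1$. Hence $W(e^{izx_1/h}w)\equiv e^{izx_1/h}W_zw$, where $W_z$ is obtained by putting $\eta_1=z$ in $\varphi$ and in the amplitude. The operator $W_z$ is microlocally unitary because $W$ is, and $U(z)\equiv e^{i(t-4\epsilon)z/h}W_z$.
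\end{proof}

\section{Grushin problem on the whole energy surface}\label{gr}

Define $\cP(z):H_h^{k_0}(X)\oplus\cH\to L^2(X)\oplus\cH$ as in \eqref{eq:gr}, with
\[
R_-(z)v=\sum_jK_{j,g}(z)(\alpha(z)v)_j\,,\qquad R_+(z)=R_-(\bar z)^*\,,\qquad D=I-\tfrac12\alpha^2\,.
\]
It is a holomorphic family of Fredholm operators of index $0$. We study tempered solutions of
\begin{equation}\label{eq:sys}
\cA u-R_-u_-=f\,,\qquad R_+u+Du_-=v\,.
\end{equation}

\begin{lem}\label{l:jump}
Let $m=\kappa_j(0,\lambda,y)$ be a section point, and suppose that $f\equiv0$ near $\Phi^{[-3\epsilon,3\epsilon]}m$. Then, near $m$,
\begin{equation}\label{eq:jump}
v-u_-\equiv\alpha w^-\,,\qquad w^+\equiv c\,w^-+\alpha v\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\Theta(x_1)=\int_{-\infty}^{x_1}g$, and drop the index $j$. By \eqref{eq:KC}, $\cA$ annihilates $u-K_{b_0\Theta}\alpha u_-$ near the segment, and this function has incoming data $w^-$. So \eqref{eq:ode} gives $u\equiv K_{b_0}w^-+K_{b_0\Theta}\alpha u_-$ there. Since $\int g\Theta=\frac12$ and $\int g_+\Theta=1$,
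\[
R_+u\equiv\alpha w^-+\tfrac12\alpha^2u_-\,,\qquad w^+\equiv w^-+\alpha u_-\,.
\]
Now use the second equation in \eqref{eq:sys}.
\end{proof}

Let $Y$ be a tempered operator between any two of the spaces $L^2(X)$ and $\cH$. We say that $Y$ {\em has times in} $[s,t]$ if, for $m\in\Sigma_\lambda$ and tempered $w$,
\[
\WF(w)\cap\Phi^{[-t,-s]}m=\emptyset\quad\Longrightarrow\quad m\notin\WF(Yw)\,.
\]
For elements of $\cH$, only section points are counted here. These intervals add under composition. The operators $R_\pm$ and $\partial_zR_\pm$ have times in $[-\epsilon,\epsilon]$.

\begin{prop}\label{p:inv}
For $z\in\Omega_L$, $\cP(z)$ has a tempered holomorphic inverse. Writing it as in \eqref{eq:gr}, the operators $E$ and $E_\pm$ have times in $[-4\epsilon,T_0+7\epsilon]$.
\end{prop}

\begin{proof}
Let $m\in\Sigma_\lambda$, and suppose that $\WF(f)$ and $\WF(v)$ miss $\Phi^{[-T_0-7\epsilon,4\epsilon]}m$. There is an opaque point $\Phi^{-t}m$ with $4\epsilon<t<T_0+4\epsilon$. By \eqref{eq:jump} we have $w^+\equiv0$ there, so by \eqref{eq:ode} $u\equiv0$ just after it.

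Now follow the orbit forward. The set $\WF(R_-u_-)$ lies within time $\epsilon$ of the active points of $\WF(u_-)$. By \eqref{eq:duh}, $u\equiv0$ persists up to $x_1=-\epsilon$ before the next section point. At that point $w^-\equiv0$, hence $u_-\equiv0$ by \eqref{eq:jump}, and $u\equiv0$ persists across it. After finitely many steps we find that $m\notin\WF(u)$, and that $m\notin\WF(u_-)$ if $m$ is a section point. This gives the statement about times, once the inverse is known to be tempered.

If $\|u\|+\|u_-\|\le h^{-N}(\|f\|+\|v\|)$ failed for every $N$, there would be a sequence with $\|u\|+\|u_-\|=1$ and $f,v=\OO(h^\infty)$. By the above, $\WF(u)$ misses $\Sigma_\lambda$. Hence $R_+u=\OO(h^\infty)$, and $u_-=\OO(h^\infty)$ because $D^{-1}$ is bounded. Then $\cA u=\OO(h^\infty)$, so $u$ is concentrated on $\Sigma_\lambda$ and $u=\OO(h^\infty)$. This is a contradiction. As the index is $0$, the estimate gives invertibility.
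\end{proof}

\noindent{\bf Definition.} {\em The global quantum monodromy operator is the operator $M(z):\cH\to\cH$ for which $I-M(z)$ is the lower right entry of $\cP(z)^{-1}$.}

\begin{prop}\label{p:M}
Let $m_0\in\Sigma_\lambda$ be active. Let $m_1,\dots,m_r$ be the successive active points on its backward orbit, up to the first opaque one, $m_r$. Let $U_l$ be the operator of Lemma \ref{l:U} for the segment from $m_l$ to $m_{l-1}$. Then for $z\in\Omega_L$ with $\Re z$ near $\lambda$, and any cut-off $B$ to a small neighbourhood of $m_0$,
\begin{equation}\label{eq:M}
BM=B\sum_{l=1}^r\alpha\,U_1\,c\,U_2\cdots c\,U_l\,\alpha+\OO(h^\infty)\,.
\end{equation}
The range of $M$ is concentrated on the active points, and $M$ has times in $[\tau,T_0]$.
\end{prop}

\begin{proof}
Take $f=0$ in \eqref{eq:sys}. Then $Mv=v-u_-=R_+u-\frac12\alpha^2u_-$ lies in the range of $\alpha$, so it is concentrated on the active points.

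The active set is compact and the opaque set is open in the sections. Hence the backward orbit of a section point close to $m_0$ crosses the sections near $m_1,\dots,m_r$, is opaque at the last crossing, and has no other active point in between. By \eqref{eq:jump} and Lemma \ref{l:U}, $Mv\equiv\alpha w^-$ near $m_0$, and
\[
w^-\equiv U_l(c\,w^-+\alpha v)\quad\text{near }m_{l-1}\,,\qquad1\le l\le r\,.
\]
Since $c\,w^-\equiv0$ near $m_r$, substitution gives \eqref{eq:M}. The time from each $m_l$ to $m_0$ lies in $[\tau,T_0]$.
\end{proof}

With a partition of unity and Lemma \ref{l:U}(c), this is the statement about Fourier integral operators in Theorem \ref{t:1}.

\medskip
\noindent{\bf Remark.} Suppose that a closed orbit has $q$ active points, all opaque. Near each of them $M^q$ is then the transport once around the orbit, which is the monodromy operator of \cite{SZ}. The identity $\tr M^{k-1}\partial_zM=k^{-1}\partial_z\tr M^k$ shows that the orbit contributes to \eqref{eq:main} the terms found there.

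\medskip
Away from the spectrum of $P$, solving \eqref{eq:sys} gives
\begin{equation}\label{eq:schur}
\begin{gathered}
(I-M)^{-1}=D+R_+\cA^{-1}R_-\,,\qquad\cA^{-1}=E-E_+(I-M)^{-1}E_-\,,\\
E_+=\cA^{-1}R_-(I-M)\,,\qquad E_-=-(I-M)R_+\cA^{-1}\,.
\end{gathered}
\end{equation}

\begin{prop}\label{p:con}
For $z\in\II_1$,
\begin{equation}\label{eq:flux}
(I-M)+(I-M)^*=(I-M)^*(I+c)(I-M)\,.
\end{equation}
For $\Re z$ near $\overline\II$ and $0\le\Im z\le Lh\log(1/h)$,
\begin{equation}\label{eq:dec}
\|M(z)\|\le e^{-\tau\Im z/3h}\,.
\end{equation}
\end{prop}

\begin{proof}
For real $z$ outside the spectrum, $R_+\cA^{-1}R_-$ is skew-adjoint. So the first formula in \eqref{eq:schur} and $2D=I+c$ give \eqref{eq:flux}, which extends to all of $\II_1$ by continuity. It is equivalent to $I-M^*M=(I-M)^*c(I-M)$, so $\|M\|\le1$ on $\II_1$.

By \eqref{eq:M} and Lemma \ref{l:U}(a), the subharmonic function $\log\|M(z)\|+\tau\Im z/2h$ is bounded above by a constant $C$ in the upper half of $\Omega_{2L}$. It is at most $0$ on the real axis. Consider the upper half disc with centre $\Re z$ and radius $\nu_0=Lh\log(1/h)$. The harmonic measure of its arc at $z$ is $\frac4\pi\arctan(\Im z/\nu_0)$. Hence the function is at most $4C\Im z/\pi\nu_0$, which is at most $\tau\Im z/6h$ for small $h$.
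\end{proof}

\section{Proof of the trace formula}\label{pf}

We prove Theorem \ref{t:1} together with the following complement.

\begin{thm}\label{t:2}
Let $\phi\in\CIc(\II)$.

\noindent{\rm(a)} Let $A$ be a self-adjoint pseudodifferential operator of order $0$, and let $A^\sharp=-E_-AE_+:\cH\to\cH$. Then
\begin{equation}\label{eq:A}
\tr\phi(P)A=\int\phi\,\rho_A\,dz+\frac1{\pi h}\sum_{k\ge1}\int\phi\,\Re\tr\big(M^kA^\sharp\big)\,dz\,,
\end{equation}
where $\rho_A$ has the expansion \eqref{eq:weyl}. The series converges absolutely, and Theorem \ref{t:1}{\rm(iii)} holds for it.

\noindent{\rm(b)} For $z\in\II$ the matrix $\cU=-c+(I+c)^{1/2}M(I+c)^{1/2}$ is unitary, and
\begin{equation}\label{eq:U}
\tr\phi(P)=\lim_{K\to\infty}\frac1{2\pi i}\sum_{|k|\le K}\int\phi\,\tr\big(\cU^{k-1}\partial_z\cU\big)\,dz\,.
\end{equation}
The term $k=0$ equals $\int\phi\rho\,dz$.
\end{thm}

The following lemma keeps closed orbits out of the smooth terms.

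\begin{lem}\label{l:tr}
Let $Y$ be a tempered operator of rank $\OO(h^{-n})$ on $L^2(X)$, respectively on $\cH$, whose range is concentrated on $\Sigma_\lambda$, respectively on the active points. If $Y$ has times in $[s,t]\subset(0,T_*)$, then $\tr Y=\OO(h^\infty)$.
\end{lem}

\begin{proof}
No $m\in\Sigma_\lambda$ belongs to $\Phi^{[-t,-s]}m$. So we can choose finitely many cut-offs $B_l$, with $\sum B_l^2=I$ microlocally near the set in question, and with wave front sets so small that $B_lYB_lw=\OO(h^\infty)$ for every tempered $w$. Then $\|B_lYB_l\|=\OO(h^\infty)$. In view of the bound on the rank, $\tr Y=\sum\tr B_lYB_l+\OO(h^\infty)=\OO(h^\infty)$.
\end{proof}

\noindent{\em Proof of Theorems \ref{t:1} and \ref{t:2}.} Primes denote derivatives in $z$. Write the second formula in \eqref{eq:schur} as
\[
\cA^{-1}=E_1+Q\,,\qquad E_1=E-E_+E_-\,,\qquad Q=-E_+M(I-M)^{-1}E_-\,.
\]
The operator $E_1$ is holomorphic, and $Q$ is meromorphic of finite rank. Let $z_l$ be the eigenvalues of $P$ in $\II_1$, repeated according to multiplicity, and let $u_l$ be orthonormal eigenfunctions. Then
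\begin{equation}\label{eq:q}
q_A(z):=\frac1{\pi h}\tr AQ=\frac1{\pi h}\tr M(I-M)^{-1}A^\sharp=\sum_l\frac{\langle Au_l,u_l\rangle}{\pi i(z_l-z)}+\text{holomorphic}\,.
\end{equation}
The polar part is purely imaginary on the real axis. So $\rho_A:=-\Re q_A$ extends smoothly to $\II_1$, and as distributions
\begin{equation}\label{eq:bv}
\Re q_A(z+i0)=\sum_l\langle Au_l,u_l\rangle\,\delta(z-z_l)-\rho_A(z)\,.
\end{equation}

\medskip\noindent{\em The smooth term.} For real $z$, $\cA^{-1}$ is skew-adjoint, so
\[
\rho_A=(2\pi h)^{-1}\tr A(E_1+E_1^*)\,.
\]
We compare $E_1$ with a short time resolvent. Put
\[
G=\int_0^\infty\theta(t)e^{-t\cA}\psi(P)\,dt+\cA^{-1}(I-\psi(P))\,,\qquad S=-\int_0^\infty\partial_t\theta(t)\,e^{-t\cA}\psi(P)\,dt\,.
\]
Both are holomorphic in $\Omega_L$, and $\cA G=I-S$. They have times in $[0,30\epsilon]$ and $[20\epsilon,30\epsilon]$ respectively. Integration by parts in $t$ shows that the range of $S$ is concentrated on $\Sigma_\lambda$. Applying $\cP^{-1}$ to $\cP(Gf,0)=((I-S)f,R_+Gf)$ gives
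\[
G=E(I-S)+E_+R_+G\,,\qquad0=E_-(I-S)+(I-M)R_+G\,.
\]
Subtracting $E_+$ times the second identity from the first, we get
\[
E_1=G+E_1S-E_+MR_+G\,.
\]
The last two terms have times in $[12\epsilon,2T_0+44\epsilon]\subset(0,T_*)$, and their ranges are concentrated on $\Sigma_\lambda$ by ellipticity. By Lemma \ref{l:tr}, $\tr A(E_1-G)=\OO(h^\infty)$ in $\Omega_L$, and by Cauchy's inequalities the same holds for its derivatives. For real $z$ we have $G+G^*=\int_\RR\theta(t)e^{-t\cA}\psi(P)\,dt$. Thus $\rho_A$ has the expansion \eqref{eq:weyl}.

\medskip\noindent{\em The determinant.} The lower right entry of $(\cP^{-1})'=-\cP^{-1}\cP'\cP^{-1}$ is
\[
M'=-\tfrac ihE_-E_+-E_-R_-'(I-M)+(I-M)R_+'E_++(I-M)D'(I-M)\,.
\]
Multiply by $M(I-M)^{-1}$, take traces, and add $\tr M'$. With $\zeta=\det(I-M)$, this gives
\begin{equation}\label{eq:zeta}
\begin{gathered}
-\zeta'/\zeta=\tr(I-M)^{-1}M'=\pi i\,q_I+r\,,\\
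r=(\tr M)'+\tr M\big(R_+'E_+-E_-R_-'+D'(I-M)\big)\,.
\end{gathered}
\end{equation}
The function $r$ is holomorphic. The operators whose traces appear in it have times in $[\tau-5\epsilon,2T_0+8\epsilon]$, so $r=\OO(h^\infty)$ with all derivatives by Lemma \ref{l:tr}. By \eqref{eq:q} and \eqref{eq:zeta}, the zeros of $\zeta$ are the $z_l$, with multiplicities. This completes the proof of Theorem \ref{t:1}(i).

Put $\rho=\rho_I-\Im r/\pi$. It has the required expansion, $\rho=\pi^{-1}\Im(\zeta'/\zeta)$ on the real axis away from the $z_l$, and by \eqref{eq:bv}
\begin{equation}\label{eq:bv2}
\frac1\pi\Im\tr\big((I-M)^{-1}M'\big)(z+i0)=\sum_l\delta(z-z_l)-\rho(z)\,.
\end{equation}

\medskip\noindent{\em The series.} Let $b_k$ denote either $\tr M^{k-1}M'$ or $h^{-1}\tr M^kA^\sharp$. Let $0<\nu=\Im z\le\nu_0=Lh\log(1/h)$. By \eqref{eq:dec} and Cauchy's inequality, $\|M'\|\le1/\nu$. By \eqref{eq:schur} and $\|\cA^{-1}\|\le h/\nu$, we have $\|A^\sharp\|\le C(h/\nu)^2e^{2\epsilon\nu/h}$. In both cases it follows that, for $K\ge0$,
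\begin{equation}\label{eq:bk}
\sum_{k>K}|b_k(z)|\le Ch^{-n}(1+h/\nu)^3e^{-K\tau\nu/3h}\,.
\end{equation}
Let $\tilde\chi$ be an almost analytic extension of $\chi\in\CIc(\II)$. If $F$ is holomorphic above the real axis and $F=\OO(\nu^{-3})$, Stokes's formula gives
\begin{equation}\label{eq:st}
\langle F(\cdot+i0),\chi\rangle=\int(F\tilde\chi)(x+i\nu_0)\,dx+2i\iint_{0<\nu<\nu_0}F\,\bar\partial\tilde\chi\,dx\,d\nu\,.
\end{equation}
Take $\chi=\phi$, and apply this to each $b_k$ and to their sum. By \eqref{eq:bk} and dominated convergence, $\sum_k\int\phi\,b_k\,dz$ converges absolutely to $\langle(\sum_kb_k)(\cdot+i0),\phi\rangle$. Together with \eqref{eq:bv2} and \eqref{eq:bv}, this proves \eqref{eq:main} and \eqref{eq:A}.

For the truncation, apply \eqref{eq:st} to $F=f(z/h)\sum_{k>K}b_k$, and likewise with $\bar f$ and $\bar\chi$. We have $|f(z/h)|\le\|\hat f\|_{L^1}e^{T\nu/h}$ and $K\tau/3\ge T+\tau/3$. So for every $N\ge3$ the tail is bounded by a constant times
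\[
h^{-n}\|\hat f\|_{L^1}\Big(h^{\tau L/3}+\int_0^\infty\nu^N(1+h/\nu)^3e^{-\tau\nu/3h}\,d\nu\Big)\,.
\]
The integral is $\OO(h^{N+1})$, and $L$ and $N$ are arbitrary.

\medskip\noindent{\em The unitary form.} Put $B_s=(I+sc)^{1/2}(I-M)(I+sc)^{1/2}$ for $0\le s\le1$, so that $B_1=I-\cU$. By \eqref{eq:flux}, $B_1+B_1^*=B_1^*B_1$, which says that $\cU$ is unitary. As $\det B_s$ is a positive multiple of $\zeta$,
\[
\det(-\cU)=\det B_1/\overline{\det B_1}=\zeta/\bar\zeta\,,\qquad\text{hence}\qquad\frac1{2\pi i}\tr\cU^{-1}\cU'=\rho\,.
\]
The terms $\pm k$ in \eqref{eq:U} add up to $-(\pi k)^{-1}\int\phi'\,\Im\tr\cU^k\,dz$. The $k$-th term of \eqref{eq:main} is the same expression with $M$ in place of $\cU$.

The sums $\sum_{k\le K}\Im w^k/k$ are uniformly bounded for $|w|\le1$, and tend to $-\arg(1-w)$ for $w\neq1$. By dominated convergence, it is enough to check that, for $z\neq z_l$, the sum of the principal arguments of the eigenvalues of $B_s$ is the same at $s=0$ and $s=1$. Since $B_s$ is invertible and $B_s+B_s^*\ge0$, this sum is continuous in $s$. It is congruent to $\arg\zeta$ modulo $2\pi$, so it is constant. \qed

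\medskip
\noindent{\bf Remark.} The operator $M$ moves points forward along the flow but is only a contraction. The operator $\cU$ is unitary but contains the term $-c$, and equals $-I$ microlocally away from the active set. One cannot have a compactly microlocalized Fourier integral operator and unitarity together. Indeed, let $W(h)$ be a finite sum of such operators on $L^2(\RR^d)^J$. Modulo $\OO(h^\infty)$, it is compact and norm continuous in $h$. If $W^*W$ is within $o(1)$ of an orthogonal projection, then $\frac12$ is not in its spectrum for small $h$, so the rank of that projection is independent of $h$. But a unitary matrix of bounded size, with $z$-derivative $\OO(1/h)$, cannot produce a Weyl term of order $h^{-n}$.

\section{Trace formula for Anosov flows}\label{an}

Suppose now that $0\in\II$ and that the flow on $\Sigma_0$ is Anosov. We expand $\tr M(z)^k$ with a remainder which is uniform in $k$. Coherent states were used for the trace formula in \cite{CRR}, and for long times in \cite{Fa}; here we insert them between all the factors. Below, $C$ and $c_0$ are positive constants which never depend on $k$ or on the order of an expansion. The variables $y,y'$ range over $J$ copies of $T^*\RR^d$.

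\begin{lem}\label{l:ker}
For real $z$ near $0$,
\begin{equation}\label{eq:ker}
\langle M(z)e_y,e_{y'}\rangle=\sum_\sigma e^{i\varphi_\sigma(y',y,z)/h}b_\sigma(y',y,z,h)+\OO\big(h^\infty\langle(y,y')\rangle^{-\infty}\big)\,.
\end{equation}
The sum is finite, and each $\sigma$ corresponds to a Poincar\'e map $F_{\sigma,z}$ with flight time at least $\tau$. The amplitude $b_\sigma$ is smooth up to $h=0$ and compactly supported in $(y',y)$. The phase is smooth near its support, and satisfies there
\begin{equation}\label{eq:im}
\Im\varphi_\sigma\ge c_0|y'-F_{\sigma,z}(y)|^2\,.
\end{equation}
At points of the graph of $F_{\sigma,z}$, $\varphi_\sigma$ is real and $d_{y',y}\varphi_\sigma=\xi'\,dq'-\xi\,dq$.
\end{lem}

\begin{proof}
By Proposition \ref{p:M}, $M$ is a finite sum of Fourier integral operators with real phases $\varphi(\tilde x,x,\vartheta,z)$. Their matrix elements are integrals in $(\tilde x,x,\vartheta)$ with the phase
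\[
\varphi+\xi\cdot(x-q)-\xi'\cdot(\tilde x-q')+\tfrac i2\big(|x-q|^2+|\tilde x-q'|^2\big)\,.
\]
This has a real critical point exactly when $y'=F_{\sigma,z}(y)$. The point has $x=q$, $\tilde x=q'$, and is non-degenerate. Complex stationary phase with parameters (\cite{MS}, \cite[Theorem 7.7.12]{Hor}) and Borel's lemma give \eqref{eq:ker}, with $\varphi_\sigma$ the critical value. The decay at infinity comes from $M=\Pi M\Pi$.

On the graph, the value and the differential of $\varphi_\sigma$ are read off from the displayed phase. The Hessian of $\Im\varphi_\sigma$ there depends only on the quadratic part of that phase. It is therefore the same as for the matrix elements of a metaplectic operator between Gaussians, and is positive definite transversally to the graph. This gives \eqref{eq:im} near the graph, and elsewhere the matrix elements are $\OO(h^\infty)$.
\end{proof}

Subdivide the amplitudes so that each $b_\sigma$ is supported in a set $O_\sigma$ of diameter at most $\delta$, with $\delta$ to be fixed. The $\varphi_\sigma$ and $F_{\sigma,z}$ are unchanged, and remain defined in neighbourhoods whose size is independent of $\delta$. For small $z$, by \eqref{eq:im}, we may discard the pieces whose support misses the graph of $F_{\sigma,0}$.

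For a word $\bs=(\sigma_1,\dots,\sigma_k)$ and $\by=(y_l)_{l\in{\mathbb Z}/k}$, put
\begin{gather*}
\varphi_\bs=\sum_l\varphi_{\sigma_l}(y_{l+1},y_l,z)\,,\qquad b_\bs=\prod_lb_{\sigma_l}(y_{l+1},y_l,z,h)\,,\\
O_\bs=\{\by:\ (y_{l+1},y_l)\in O_{\sigma_l}\text{ for all }l\}\,,\qquad\cF(\by)=\big(y_{l+1}-F_{\sigma_l,0}(y_l)\big)_l\,.
\end{gather*}
The operator with kernel $(2\pi h)^{-d}\langle Me_y,e_{y'}\rangle$ is unitarily equivalent to $M\oplus0$. It is thus a contraction, with Hilbert--Schmidt norm $\OO(h^{-d/2})$, and dropping the remainder in \eqref{eq:ker} changes it by $\OO(h^\infty)$ in that norm. Telescoping the $k$-th powers, or integrating over the diagonal if $k=1$, gives
\begin{equation}\label{eq:path}
\tr M(z)^k=\sum_\bs(2\pi h)^{-dk}\int e^{i\varphi_\bs/h}b_\bs\,d\by+k\big(1+\OO(h^\infty)\big)^k\OO(h^\infty)\,.
\end{equation}
There are at most $C^k$ words. The next statement is the shadowing lemma, with its usual proof by the inverse function theorem, in an $\ell^2$ form.

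\begin{lem}\label{l:sh}
Let $\delta$ be small enough. For every word with $O_\bs\neq\emptyset$ there is a zero $\by^0$ of $\cF$, within $C\delta$ of $O_\bs$ in the $\ell^\infty$ norm, such that
\[
\|\by-\by^0\|_{\ell^2}\le C\|\cF(\by)\|_{\ell^2}\,,\qquad\by\in O_\bs\,.
\]
The constants do not depend on the word.
\end{lem}

\begin{proof}
Fix $\by^*\in O_\bs$, so that $\|\cF(\by^*)\|_{\ell^\infty}\le C\delta$. The Anosov splitting, projected along $H_p$, gives a continuous splitting $E^s\oplus E^u$ on the sections, invariant under the Poincar\'e maps. Flight times are at least $\tau$. So in adapted norms, $dF_{\sigma,0}$ on $E^s$ and its inverse on $E^u$ have norms at most some fixed $\beta<1$.

Choose linear maps $N_l$, tending uniformly to $I$ as $\delta\to0$, which take the splitting at $F_{\sigma_l,0}(y_l^*)$ to the one at $y^*_{l+1}$. The operator
\[
(Y_l)\longmapsto\big(Y_{l+1}-N_l\,dF_{\sigma_l,0}(y_l^*)Y_l\big)
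\]
respects the splitting. It is inverted by a geometric series, summed forward on $E^s$ and backward on $E^u$. It differs from $d\cF(\by^*)$ by $o(1)$, so $\|d\cF(\by^*)^{-1}\|\le C_1$ on both $\ell^2$ and $\ell^\infty$, uniformly in the word.

On an $\ell^\infty$ ball around $\by^*$ of fixed small radius, $\|d\cF(\by)-d\cF(\by^*)\|\le1/(2C_1)$ in both norms. For small $\delta$ this ball contains $O_\bs$. The contraction principle in $\ell^\infty$ gives $\by^0$, and the mean value theorem in $\ell^2$ gives the inequality, with constant $2C_1$.
\end{proof}

\begin{prop}\label{p:exp}
There are real numbers $S_\bs$ and functions $\beta_{\bs,j}(s)$, independent of $h$, such that $|\beta_{\bs,j}(s)|\le C_jC^k\langle s\rangle^{3j}$ and, for all $N$, all $k\ge1$ and $|s|\le h^{-1/2}$,
\[
\Big|\tr M(hs)^k-\sum_\bs e^{iS_\bs/h}\sum_{j<N}h^{j/2}\beta_{\bs,j}(s)\Big|\le C_NC^kh^{N/2}\langle s\rangle^{3N}\,.
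\]
\end{prop}

\begin{proof}
Consider a word with $O_\bs\neq\emptyset$. By Lemma \ref{l:ker}, $S_\bs=\varphi_\bs(\by^0,0)$ is real, and $d_\by\varphi_\bs(\by^0,0)=0$ because the terms $\xi\,dq$ cancel in pairs. For $Y\in\RR^{2dk}$ and $0\le t\le h^{1/2}$, put
\begin{gather*}
\Xi(t)=\varphi_\bs(\by^0+tY,t^2s)\,,\qquad\Psi(t)=\frac{\Xi(t)-S_\bs}{t^2}=\int_0^1(1-r)\,\Xi''(rt)\,dr\,,\\
H(t)=e^{i\Psi(t)}\,b_\bs(\by^0+tY,t^2s,t^2)\,,
\end{gather*}
with $H=0$ where the amplitude vanishes. The term of \eqref{eq:path} for this word, at $z=hs$, equals
\[
e^{iS_\bs/h}(2\pi)^{-dk}\int H(h^{1/2})\,dY\,.
\]
Suppose that $\by^0+tY\in O_\bs$. Then \eqref{eq:im}, Lemma \ref{l:sh} and $F_{\sigma,z}=F_{\sigma,0}+\OO(z)$ give
\[
\Im\Psi(t)\ge|Y|^2/C-Ck\,t^2s^2\ge|Y|^2/C-Ck\,.
\]
Write $\varrho=1+|Y|+|s|$. The phase is a sum of $k$ functions from a fixed finite family, so $|\Psi^{(j)}|\le C_jk\varrho^{j+2}$. In a $j$-th derivative of the product $b_\bs$ at most $j$ factors are differentiated, so that derivative is at most $C_jk^jC^k\varrho^j$. Hence, for $0<t\le h^{1/2}$ and by continuity at $t=0$,
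\[
|H^{(j)}(t)|\le C_jk^jC^k\varrho^{3j}e^{-|Y|^2/C}\,.
\]
The integral of the right hand side over $\RR^{2dk}$ is at most $C_jC^k\langle s\rangle^{3j}$, with new constants. Now apply Taylor's formula at $t=0$, with
\[
\beta_{\bs,j}(s)=\frac{(2\pi)^{-dk}}{j!}\int H^{(j)}(0)\,dY\,,
\]
and sum over the words.
\end{proof}

We recall Gutzwiller's formula for a {\em fixed} $f$ with $\hat f\in\CIc(\RR)$ \cite{Me,PU,CRR,GuSt}. Let $\chi\in\CIc(\II)$ equal $1$ near $0$. Since all closed orbits in $\Sigma_0$ are non-degenerate,
\begin{equation}\label{eq:gutz}
\tr f(P/h)\chi(P)-\int f(z/h)\chi\rho\,dz\sim\sum_\gamma e^{iS_\gamma/h}\sum_{j\ge0}h^j\langle c_{\gamma,j},\hat f\rangle\,.
\end{equation}
Here $\gamma$ runs over the closed orbits in $\Sigma_0$, with all non-zero periods $T_\gamma$, and $S_\gamma$ is the action. The distribution $c_{\gamma,j}$ is supported at $-T_\gamma$, and
\[
\langle c_{\gamma,0},\hat f\rangle=\frac{T^\#_\gamma}{2\pi}\,\frac{e^{i\pi\mu_\gamma/2-i\int_\gamma p_1dt}}{|\det(I-dC_\gamma)|^{1/2}}\,\hat f(-T_\gamma)\,,
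\]
where $T_\gamma^\#$ is the primitive period, $\mu_\gamma$ the Maslov index, $dC_\gamma$ the linear Poincar\'e map, and $p_1$ the subprincipal symbol.

\begin{thm}\label{t:3}
Suppose that the flow on $\Sigma_0$ is Anosov. There is $\Lambda>0$ with the following property. For every $N$ there are $N'$, $C_N$ and $h_N>0$ such that, for $h<h_N$, all $T\ge1$ and all $\hat f\in\CIc((-T,T))$,
\begin{multline*}
\Big|\tr f(P/h)\chi(P)-\int f(z/h)\chi\rho\,dz-\sum_\gamma e^{iS_\gamma/h}\sum_{j<N}h^j\langle c_{\gamma,j},\hat f\rangle\Big|\\
\le C_Nh^Ne^{\Lambda T}\|\hat f\|_{{\mathcal C}^{N'}}\,.
\end{multline*}
In particular, for any $C_0$ and $T\le C_0\log(1/h)$, the error is $\OO(h^{N-\Lambda C_0})\|\hat f\|_{{\mathcal C}^{N'}}$.
\end{thm}

\begin{proof}
Let $K=\lceil1+3T/\tau\rceil$. By Theorem \ref{t:1} and an integration by parts, the left hand side of \eqref{eq:gutz} equals
\[
-\sum_{k\le K}\frac1{\pi k}\int\partial_s\big(f(s)\chi(hs)\big)\Im\tr M(hs)^k\,ds+\OO(h^\infty)\|\hat f\|_{L^1}\,.
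\]
We have $|f(s)|+|f'(s)|\le C_{N'}T^2\|\hat f\|_{{\mathcal C}^{N'}}\langle s\rangle^{-N'}$ and $|\tr M^k|\le Ch^{1-n}$. So for large $N'$ the region $|s|>h^{-1/2}$ is within the claimed error. On the rest $\chi(hs)=1$. There we insert Proposition \ref{p:exp} at order $2N$, and then extend the integrals of $f'\beta_{\bs,j}$ and $f'\bar\beta_{\bs,j}$ to $\RR$. Since $\sum_{k\le K}C^k\le C'e^{C'T}$ with $C'$ independent of $N$, we obtain
\[
\sum_{j<2N}h^{j/2}\Gamma_j(1/h)+\OO_N\big(h^Ne^{\Lambda T}\|\hat f\|_{{\mathcal C}^{N'}}\big)\,.
\]
Each $\Gamma_j$ is a finite sum of exponentials $e^{\pm iS_\bs/h}$, with coefficients depending on $f$ and $T$ but not on $h$.

It remains to identify this sum. Fix $f$ and $T$, let $h\to0$, and compare with \eqref{eq:gutz}. A finite sum of exponentials $e^{iS/h}$, $S\in\RR$, which tends to $0$ as $h\to0$ vanishes identically. By induction on $j$, we get $\Gamma_{2j+1}=0$ and
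\[
\Gamma_{2j}(1/h)=\sum_\gamma e^{iS_\gamma/h}\langle c_{\gamma,j},\hat f\rangle\,.
\]
These are identities, valid for every $f$, $T$ and $h$, so the uniform estimate is the one claimed.
\end{proof}

\section*{Appendix}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{prop}{0}
\renewcommand{\thesection}{\Alph{section}}

Effective Hamiltonians depend non-linearly on the spectral parameter. We show that the count of their eigenvalues reduces exactly to the linear case.

\begin{prop}
Let $P(z)$, for $z$ near $\overline\II$, be a smooth family of self-adjoint classical operators of order $k_0$, elliptic for large $|\xi|$. Suppose that the principal symbol satisfies $\partial_zp<0$ and $d_{x,\xi}p\neq0$ where $p=0$. Then there are a self-adjoint $\widetilde P$ of order $0$ satisfying \eqref{eq:hyp}, and a smooth family of invertible elliptic operators $B(z)$, such that for $z\in\II$
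\[
P(z)=B(z)^*\big(\widetilde P-z+\OO(h^\infty)\big)B(z)\,,\qquad\dim\ker P(z)=\dim\ker(\widetilde P-z)\,.
\]
\end{prop}

\begin{proof}
Take $\II\Subset\II_1\Subset\II_2$ with the hypotheses valid near $\overline\II_2$. For each $m\in T^*X$, the function $p(\cdot,m)$ has at most one zero $z(m)$ in $\overline\II_2$. Let $\beta$ be smooth and non-decreasing, equal to the identity near $\overline\II_1$, and constant near each end of $\II_2$. Put $\tilde p(m)=\beta(z(m))$. Extend it by the upper constant where $p(\cdot,m)>0$ on $\overline\II_2$, and by the lower one where $p(\cdot,m)<0$. For $z\in\II_1$ the quotient $p/(\tilde p-z)$ is a positive elliptic symbol. Let $B_1(z)$ quantize its square root, and let $\widetilde P_1$ be a self-adjoint quantization of $\tilde p$.

Suppose that $(B_N^*)^{-1}P(z)B_N^{-1}=\widetilde P_N-z+h^NR_N(z)$, where $R_N$ is self-adjoint with principal symbol $r(z,m)$. On a slightly smaller interval we can divide:
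\[
r=r_0(m)+(\tilde p-z)\,r_1(z,m)\,,
\]
where $r_0$ is $r(\tilde p(m),m)$ multiplied by a cut-off in $\tilde p$. With self-adjoint quantizations, the operators $\widetilde P_{N+1}=\widetilde P_N+h^N\Op(r_0)$ and $B_{N+1}=(I+\frac12h^N\Op(r_1))B_N$ gain one order. The intervals can all be chosen to contain a fixed neighbourhood of $\overline\II$. Asymptotic summation gives
\[
(B^*)^{-1}P(z)B^{-1}=\widetilde P-z+R(z)\,,\qquad R\,,\ \partial_zR=\OO(h^\infty)\,.
\]

Choose $z_\pm$ in that neighbourhood, on either side of $\overline\II$, at distance at least $h^{n+1}$ from the spectrum of $\widetilde P$. The ordered eigenvalues of $\widetilde P+R(z)$ in $(z_-,z_+)$ are within $\OO(h^\infty)$ of those of $\widetilde P$, and are Lipschitz in $z$ with constant $\OO(h^\infty)$. So the $l$-th one equals $z$ at exactly one point $z_l$, and $\dim\ker P(z)=\#\{l:z_l=z\}$. Finally, move the $l$-th eigenvalue of $\widetilde P$ to $z_l$, keeping its eigenfunction. This changes $\widetilde P$ by an $\OO(h^\infty)$ smoothing operator.
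\end{proof}

On $\{p(z)=0\}$ the field $H_{\tilde p}$ is a positive multiple of $H_{p(z)}$, so the Poincar\'e maps are the same. Theorem \ref{t:1} and Theorem \ref{t:2}(b) therefore hold for $P(z)$, with $\sum_z\phi(z)\dim\ker P(z)$ in place of $\tr\phi(P)$, and with times and volumes measured by $\tilde p$.

\end{document}
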